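\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\bQ{\mathbb{Q}}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cT{\mathcal{T}}
\newcommand\GrO{\mathcal{O}}
\newcommand\homega{\widehat{\omega}}
\newcommand\AND{\quad\textrm{and}\quad}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title{On the factor $2$ in uniform polynomial approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a transcendental real number $\xi$, Davenport and Schmidt bounded the uniform exponent of polynomial approximation $\homega_n(\xi)$ by $2n-1$, and Po\"els obtained a saving of order $n^{1/3}$. We prove, in every degree $n$, that
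\[
\homega_n(\xi)\le 2n-\max\Big\{\tfrac13 n^{1/2},\ \tfrac1{12}n^{3/2}\omega_n(\xi)^{-1/2}\Big\},
\]
where $\omega_n(\xi)$ is the ordinary exponent. It follows that the factor $2$ can be lowered for each number outside Mahler's class $T$. We lower it for all numbers when the multiplicities of the roots are bounded. For separable polynomials, the uniform exponent is at most $31n/16$.
\end{abstract}

{\footnotesize
\textbf{MSC 2020}: 11J13 (Primary), 11J82 (Secondary).

\textbf{Keywords}: Uniform polynomial approximation, Gelfond's criterion, Mahler's classification, Bezoutian.
}

\section{Introduction}

Fix a transcendental real number $\xi$ and an integer $n\ge1$, and write $\|P\|$ for the largest absolute value of the coefficients of a polynomial $P$. For each $H\ge1$, the box principle provides a non-zero $P\in\bZ[X]$ of degree at most $n$ with $\|P\|\le H$ and $|P(\xi)|\ll H^{-n}$. Two exponents measure how much better one can do. Consider the inequalities
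\begin{equation}\label{eq:system}
\|P\|\le H \AND |P(\xi)|\le H^{-\omega},
\end{equation}
to be solved in non-zero integer polynomials of degree at most $n$. The \textsl{uniform exponent} $\homega_n(\xi)$ is the supremum of the $\omega$ for which they are solvable for all large $H$. The \textsl{ordinary exponent} $\omega_n(\xi)$ is obtained by asking only for an unbounded set of $H$. Thus $n\le\homega_n(\xi)\le\omega_n(\xi)$.

\medskip

The ordinary exponent may be infinite, but Davenport and Schmidt \cite[Theorem 2b]{DS} proved that
\begin{equation}\label{eq:DS}
\homega_n(\xi)\le 2n-1.
\end{equation}
For $n=2$ the optimal bound is $(3+\sqrt5)/2$, attained by the extremal numbers of Roy \cite{Roy}. For large $n$, Bugeaud and Schleischitz \cite{BS} obtained $2n-3/2+o(1)$, and Schleischitz obtained $2n-2$, see \cite{Sch18,Sch24}. Po\"els \cite[Theorem 1.1]{Poels} extended the latter bound to all $n\ge4$. He also proved \cite[Theorem 1.2]{Poels} that
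\begin{equation}\label{eq:Poels}
\homega_n(\xi)\le 2n-\tfrac13 n^{1/3}
\end{equation}
for all sufficiently large $n$, and he suggested that a saving of order $n^{1/2}$ might be possible. To our knowledge, \eqref{eq:Poels} is the best published estimate for large $n$.

All these bounds are asymptotic to $2n$. Our main result gives a saving proportional to $n$ whenever $\omega_n(\xi)/n$ is bounded, and the saving $n^{1/2}/3$ in all cases.

\begin{Thm}\label{Thm:main}
For each integer $n\ge1$ and each transcendental real number $\xi$, we have
\[
\homega_n(\xi)\le 2n-\max\bigg\{\frac{\sqrt n}{3},\ \frac{n}{12}\sqrt{\frac{n}{\omega_n(\xi)}}\bigg\},
\]
where the second term of the maximum is $0$ if $\omega_n(\xi)=\infty$.
\end{Thm}

In Mahler's classification, $\xi$ is an $S$-number if $\omega_n(\xi)/n$ is bounded, a $U$-number if some $\omega_n(\xi)$ is infinite, and a $T$-number otherwise. The $T$-numbers form a set of Hausdorff dimension zero, see \cite[Chapters 3 and 5]{Bugeaud}.

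\begin{Cor}\label{Cor:T}
If the transcendental real number $\xi$ is not a $T$-number, then
\[
\limsup_{n\to\infty}\frac{\homega_n(\xi)}{n}<2.
\]
\end{Cor}

For $U$-numbers this is already contained in \cite{BS}. Our proof shows that only polynomials with a root of high multiplicity can prevent a linear saving. For an integer $r\ge1$, let $\homega_n^{(r)}(\xi)$ be the uniform exponent obtained by allowing in \eqref{eq:system} only the polynomials whose roots have multiplicity at most $r$, as in \cite[\S3.3]{Lac}.

\begin{Thm}\label{Thm:mult}
For all integers $n,r\ge1$ and each transcendental real number $\xi$, we have
\[
\homega_n^{(r)}(\xi)\le\Big(2-\frac1{\max\{16,\,6r+5\}}\Big)n.
\]
In particular, the uniform exponent for separable polynomials is at most $31n/16$.
\end{Thm}

The numerical constants are not optimized. The statement one would most like to have is $\homega_n(\xi)\le(2-c)n$ for all $\xi$, with an absolute constant $c>0$. We do not prove it. Remark~\ref{Rem:open} describes the configuration that we are unable to exclude.

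\medskip

The bound \eqref{eq:DS} comes from the resultant of two coprime solutions of \eqref{eq:system}, which is a non-zero integer of size $\GrO(H^{2n-1-\omega})$. For \eqref{eq:Poels}, Po\"els replaces the resultant by a smaller determinant built from many solutions. We use only four solutions at a time. From them we construct a \textsl{polynomial of small degree} which is very small at $\xi$, and we apply the argument of Davenport and Schmidt in this small degree.

Suppose that $\homega_n(\xi)>2n-\delta$ with $\delta\le n/16$. As in \cite[\S5]{Poels}, each solution of \eqref{eq:system} with $\omega=2n-\delta$ and $H$ large has an irreducible factor of degree close to $n$. In Section~\ref{sec:principal} we introduce the set $\cT$ of the values of $\log H$ at which this factor changes. Inside a long gap of $\cT$, the cofactor must account for all the progress of the approximation. We show in Section~\ref{sec:gaps} that it then contains a high power of a single polynomial. On the other hand, two nearby points of $\cT$ produce a good approximation of degree less than $2\delta$. This is the main construction, carried out in Section~\ref{sec:descent} by means of a Bezoutian. If $\cT$ had no long gaps, there would be too many such approximations (Section~\ref{sec:existence}). The same comparison shows that some gaps are very long, so that $\omega_n(\xi)$ is large (Section~\ref{sec:omega}). The theorems are deduced in Section~\ref{sec:proof}.

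\section{Notation}

The transcendental real number $\xi$ and the integer $n\ge1$ are fixed. The constants implied by $\ll$, $\gg$ and $\GrO(\cdot)$, and the meaning of ``large'', depend only on $\xi$, on $n$ and on the parameter $\delta$ introduced in Section~\ref{sec:principal}. We write $\bZ[X]_{\le k}$ and $\bR[X]_{\le k}$ for the sets of polynomials of degree at most $k$.

For a non-zero $P\in\bZ[X]_{\le n}$ with Mahler measure $M(P)$, we put
\[
h(P)=\log M(P)\AND v(P)=-\log|P(\xi)|.
\]
Both functions turn products into sums. We have $h(P)\ge0$ and $h(P)=\log\|P\|+\GrO(1)$, see \cite[Appendix A]{Bugeaud}. If $P$ is constant, then $v(P)\le0$.

By an \textsl{irreducible} polynomial we mean a non-constant primitive element of $\bZ[X]$, with positive leading coefficient, which is irreducible over $\bQ$. \textsl{Coprime} means coprime in $\bQ[X]$. By Gauss's lemma, if $V$ is irreducible and $h(P)<a\,h(V)$ for an integer $a\ge1$, then $V^a$ does not divide $P$. In particular, $h(P)<h(V)$ implies that $P$ and $V$ are coprime.

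The \textsl{degree} of an element of $\bQ((1/X))$ is the largest exponent of $X$ that occurs in it, with $\deg0=-\infty$.

\section{Two consequences of the resultant}

We start with the classical inequality behind \eqref{eq:DS}, see \cite[Lemma 4.1]{Poels}.

\begin{Lem}\label{Lem:res}
If $P,Q\in\bZ[X]_{\le n}$ are non-zero and coprime, then
\[
\min\{v(P),v(Q)\}\le \deg(Q)h(P)+\deg(P)h(Q)+\GrO(1).
\]
\end{Lem}

\begin{proof}
This is clear if $P$ or $Q$ is constant. Otherwise, consider their Sylvester determinant, which is a non-zero integer. It is unchanged if we replace the constant coefficient of each of the polynomials $X^iP$ and $X^jQ$ by its value at $\xi$. Expanding it gives
\[
1\ll\|P\|^{\deg Q}\|Q\|^{\deg P}\max\{|P(\xi)|,|Q(\xi)|\}.\qedhere
\]
\end{proof}

Write a non-constant $R\in\bZ[X]_{\le n}$ as $R=cB_1\cdots B_k$, where $c\in\bZ$ and the $B_i$ are powers of distinct irreducible polynomials. We call $B_i$ a \textsl{dominant factor} of $R$ if $v(B_i)$ is maximal. The next lemma goes back to Gelfond and is a variant of \cite[Lemma 4.2]{Poels}.

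\begin{Lem}\label{Lem:dominant}
A dominant factor $B$ of $R$ satisfies $v(B)\ge v(R)-\deg(R)h(R)-\GrO(1)$.
\end{Lem}

\begin{proof}
Say $B=B_1$. For $i\ge2$, Lemma~\ref{Lem:res} gives
\[
v(B_i)\le\deg(B_1)h(B_i)+\deg(B_i)h(B_1)+\GrO(1).
\]
The sum of the right-hand sides is at most $\deg(R)h(R)+\GrO(1)$, and $v(c)\le0$.
\end{proof}

\section{Principal factors}\label{sec:principal}

From here to the end of Section~\ref{sec:omega}, we assume that $\delta$ is a real number with
\begin{equation}\label{eq:hyp}
\delta\le\frac n{16}\AND \homega_n(\xi)>w,\quad\textrm{where } w=2n-\delta.
\end{equation}
By \eqref{eq:DS} we have $\delta>1$. A \textsl{solution at $x$} is a non-zero $P\in\bZ[X]_{\le n}$ such that
\[
h(P)\le x\AND v(P)\ge wx.
\]
Since $\homega_n(\xi)>w$, there is a solution at every large $x$. Polynomials of smaller degree cannot do as well, as in \cite[Theorem 2.3]{BS} and \cite[Lemma 5.2]{Poels}.

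\begin{Lem}\label{Lem:small}
Each non-zero $R\in\bZ[X]$ of degree $e<n-\delta$ satisfies
\[
v(R)\le(n+e)h(R)+\GrO(1).
\]
\end{Lem}

\begin{proof}
By additivity we may assume that $R$ is irreducible. Discarding finitely many polynomials, we may also assume that $h(R)$ is large. A solution at $h(R)-1$ is coprime to $R$, so L\ref{Lem:res} yields
\[
\min\{v(R),\,wh(R)\}\le(n+e)h(R)+\GrO(1).
\]
The result follows because $w>n+e$.
\end{proof}

Let $P$ be a solution at a large $x$. If all its irreducible factors had degree at most some integer $e<n-\delta$, the lemma would give $wx\le(n+e)x+\GrO(1)$, which is false. So $P$ has an irreducible factor of degree at least $n-\delta$ (compare \cite[Lemma 5.3]{Poels}). This factor is unique, and we call it the \textsl{principal factor} of $P$. The cofactor has degree at most $\delta$. Consequently, if two solutions have different principal factors, then their greatest common divisor has degree at most $\delta$. Applying Lemma~\ref{Lem:small} to the cofactor, we see that the principal factor $Q$ of a solution at $x$ satisfies
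\begin{equation}\label{eq:vQ}
v(Q)\ge wx-(n+\delta)x-\GrO(1)=(n-2\delta)x-\GrO(1).
\end{equation}

\begin{Def}
Fix $x_*>0$ such that solutions exist and have a principal factor at each $x\ge x_*$. We denote by $\cT$ the set of all $x\ge x_*$ at which there are two solutions with different principal factors.
\end{Def}

For an irreducible $Q$, let $E_Q$ be the set of all $x\ge x_*$ at which some solution has principal factor $Q$. A given polynomial is a solution on a compact interval, and a bounded set meets only finitely many of these intervals. Hence the sets $E_Q$ form a locally finite closed cover of $[x_*,\infty)$. It follows that $\cT$ is closed and, by connectedness, that each subinterval of $[x_*,\infty)$ which avoids $\cT$ lies in a single $E_Q$. Since each $E_Q$ is bounded by \eqref{eq:vQ}, the set $\cT$ is unbounded.

\begin{Def}
A \textsl{gap} is a non-empty interval $(x_0,x_1)$ which is disjoint from $\cT$ and whose endpoints lie in $\cT$. It is \textsl{long} if $x_1>3x_0/2$. The solutions at the points of a gap all have the same principal factor $Q$, which we call the \textsl{principal factor of the gap}. It satisfies $h(Q)\le x_0$.
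\end{Def}

\section{Long gaps and multiple roots}\label{sec:gaps}

The goal of this section is the following result.

\begin{Prop}\label{Prop:gap}
Let $(x_0,x_1)$ be a long gap with $x_1$ large, let $Q$ be its principal factor, and put $\ell=x_1-h(Q)$, so that $\ell\ge x_1/3$. Then every solution at $x_1-1$ is divisible by a power $V^a$ of an irreducible polynomial such that
\begin{equation}\label{eq:Va}
\deg(V^a)\le\delta,\qquad h(V^a)<\ell,\qquad v(V^a)\ge(n-3\delta)\ell-\GrO(1),
\end{equation}
and
\begin{equation}\label{eq:a}
(6a+5)\delta\ge n.
\end{equation}
\end{Prop}

Since $n\ge16\delta$, inequality \eqref{eq:a} forces $a\ge2$, and then $9a>6a+5$. We thus have
\begin{equation}\label{eq:V}
a>\frac n{9\delta},\qquad \deg V\le\frac\delta2,\qquad v(V)\ge(n-3\delta)h(V)-\GrO(1).
\end{equation}
Moreover $v(V)$ tends to infinity with $x_1$, and therefore so does $h(V)$.

\begin{proof}
Write $\deg Q=n-e$. Since $x_1\in\cT$, some solution at $x_1$ is coprime to $Q$. As $nh(Q)+nx_1\le5nx_1/3$ and $w>5n/3$, Lemma~\ref{Lem:res} gives
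\[
v(Q)\le nh(Q)+(n-e)x_1+\GrO(1).
\]
Let $QR$ be a solution at a point $x$ of the gap. Then $\deg R\le e$ and $h(R)\le x-h(Q)\le x_1$, and the above estimate implies that
\begin{equation}\label{eq:cofactor}
v(R)-e\,h(R)\ge n\ell-\delta x_1-w(x_1-x)-\GrO(1).
\end{equation}
If the right-hand side is positive, then $R$ is not constant. By Lemma~\ref{Lem:dominant}, the same lower bound then holds for $v(B)$, where $B$ is a dominant factor of $R$.

\medskip

We first apply this to the given solution at $x=x_1-1$. Let $V^a$ be a dominant factor of its cofactor, and put $d=\deg V$ and $b=h(V)$. Then $ad\le\delta$, $ab\le\ell-1$ and
\[
v(V^a)\ge n\ell-\delta x_1-\GrO(1).
\]
This proves \eqref{eq:Va}. Together with Lemma~\ref{Lem:small} applied to $V$, it also gives
\begin{equation}\label{eq:ab}
(n+d)ab\ge n\ell-\delta x_1-\GrO(1).
\end{equation}
Set $\Delta=\ell-ab>0$ and $E=d\ell+\delta x_1\le4\delta\ell$. Then \eqref{eq:ab} reads
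\begin{equation}\label{eq:Delta}
(n+d)\Delta\le E+\GrO(1).
\end{equation}

We now move to the point $x=h(Q)+ab-1=x_1-\Delta-1$. It lies in the gap because $\Delta\le\ell/4+\GrO(1)$. Let $QR'$ be a solution at $x$. Since $w\Delta\le2E+\GrO(1)$, the estimate \eqref{eq:cofactor} shows that $R'$ has a dominant factor $B$ with
\begin{equation}\label{eq:B}
v(B)\ge n\ell-\delta x_1-w\Delta-\GrO(1)\ge(n-11\delta)\ell-\GrO(1).
\end{equation}
Thus $v(B)$ and $v(V^a)$ are both at least $5\delta\ell-\GrO(1)$. If $B$ and $V^a$ were coprime, Lemma~\ref{Lem:res} would bound one of these numbers by $2\delta\ell+\GrO(1)$. So $B$ is a power of $V$. Its exponent is at most $a-1$, as $h(R')<ab$. Hence $v(B)\le(a-1)(n+d)b+\GrO(1)$. Comparing this with the first inequality in \eqref{eq:B} and using \eqref{eq:Delta}, we find
\begin{align*}
(n+d)b&\le(n+d)(\ell-\Delta)-n\ell+\delta x_1+w\Delta+\GrO(1)\\
&=E+(w-n-d)\Delta+\GrO(1)\le2E+\GrO(1).
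\end{align*}
We insert this into \eqref{eq:ab}. Since $ad\le\delta$ and $x_1\le3\ell$, we obtain
\[
n\ell\le\delta x_1+2aE+\GrO(1)\le(6a+5)\delta\ell+\GrO(1).
\]
The integer $a$ belongs to a fixed finite set and $\ell$ is large, so \eqref{eq:a} follows.
\end{proof}

\section{Construction of approximations of small degree}\label{sec:descent}

Put
\[
m=\lfloor2\delta\rfloor-2\AND N=2n-2-m.
\]
Since $1<\delta\le n/16$, we have $m\ge0$, $m+2>\delta$ and $N\ge n$. We prove the following.

\begin{Prop}\label{Prop:descent}
Let $x,x'\in\cT$ be large, with $x<x'\le3x/2$. There is a non-zero $A\in\bZ[X]_{\le m}$ such that
\[
h(A)<x'\AND v(A)\ge w(x'-x)-x.
\]
\end{Prop}

The first step attaches to $x$ an integral linear form on $\bR[X]_{\le N}$, that is, one which takes integer values on $\bZ[X]_{\le N}$. It corresponds to a good simultaneous approximation to $1,\xi,\dots,\xi^N$. The idea of locating the multiples of good polynomials among the successive minima in a higher degree is used by Schleischitz in \cite{Sch18}.

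\begin{Lem}\label{Lem:form}
There is a constant $\eta>0$ with the following property. For each large $x\in\cT$, there exist a non-zero integral linear form $y$ on $\bR[X]_{\le N}$ and coprime polynomials $F_1,F_2\in\bZ[X]_{\le n}$ such that
\begin{equation}\label{eq:y}
|y(P)|\le e^{-(3/2+\eta)x}\max\big\{\|P\|,\ e^{(w+1)x}|P(\xi)|\big\}\qquad(P\in\bR[X]_{\le N}),
\end{equation}
and $y(X^lF_i)=0$ for $i=1,2$ and $0\le l\le N-n$.
\end{Lem}

\begin{proof}
Take two solutions at $x$ with different principal factors and write them as $GF_1$ and $GF_2$, where $G\in\bZ[X]$ and $F_1,F_2\in\bZ[X]$ are coprime. Then $\deg G\le\delta$ and $\deg F_i\ge n-\delta$. Put
\[
g=h(G),\qquad u=x-g,\qquad s=u+wx-(n+\delta)g.
\]
As $0\le g\le x$, we have $0\le s\le(w+1)x$. Define a norm on $\bR[X]_{\le N}$ by
\[
|P|_s=\max\{\|P\|,\ e^s|P(\xi)|\},
\]
and let $\lambda_1\le\dots\le\lambda_{N+1}$ be the successive minima of $\bZ[X]_{\le N}$ for this norm. The unit ball has volume $\ll e^{-s}$, so Minkowski's second theorem gives $\lambda_1\cdots\lambda_{N+1}\gg e^s$.

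By Lemma~\ref{Lem:small} applied to $G$, we have $|X^lF_i|_s\ll e^u$ for $i=1,2$ and $0\le l\le N-n$. These $2(n-1-m)$ polynomials are linearly independent, because $F_1,F_2$ are coprime and $N-n=n-2-m<\deg F_i$. So all but the last $m+1$ minima are $\ll e^u$, and
\begin{align*}
(m+1)\log\lambda_{N+1}&\ge s-2(n-1-m)u-\GrO(1)\\
&=(2m+3-\delta)x+(n-\delta-2m-3)g-\GrO(1).
\end{align*}
The coefficient of $g$ is at least $n-5\delta+1>0$. Since $m+1>2\delta-2$, we may define $\eta>0$ by
\[
\frac{2m+3-\delta}{m+1}=2-\frac{\delta-1}{m+1}=\frac32+2\eta.
\]
Then $\lambda_{N+1}\gg e^{(3/2+2\eta)x}$. By Mahler's theorem on polar convex bodies \cite[Chapter VIII, Theorem VI]{Cassels}, the first minimum of the dual lattice for the dual norm is at most $(N+1)!/\lambda_{N+1}$. In other words, there is a non-zero integral linear form $y$ with
\[
|y(P)|\ll e^{-(3/2+2\eta)x}|P|_s\qquad(P\in\bR[X]_{\le N}).
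\]
This implies \eqref{eq:y} for large $x$. It also shows that the integers $y(X^lF_i)$ have absolute value less than $1$, so they vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:descent}]
Let $y,F_1,F_2$ be given by Lemma~\ref{Lem:form} at $x$, and let $P_1,P_2$ be solutions at $x'$ with different principal factors. For $0\le l\le N-n$, the estimate \eqref{eq:y} gives $|y(X^lP_i)|\ll e^{x'-(3/2+\eta)x}\le e^{-\eta x}$, and so $y(X^lP_i)=0$. Consider the Bezoutian
\[
B(X,T)=\frac{P_1(X)P_2(T)-P_1(T)P_2(X)}{X-T}\in\bZ[X,T].
\]
It is symmetric and has degree at most $n-1$ in each variable. We define
\[
A(X)=y_T\big(B(X,T)\big)\in\bZ[X],
\]
where $y_T$ means that $y$ is applied in the variable $T$.

\medskip

\noindent\textsl{The degree of $A$.} We use the classical formalism of Pad\'e approximation. Put
\[
\varphi=\sum_{k=0}^Ny(T^k)X^{-k-1}.
\]
For $P\in\bZ[X]_{\le n}$, the polynomial part of $P\varphi$ is
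\[
\widetilde P(X)=y_T\Big(\frac{P(X)-P(T)}{X-T}\Big),
\]
and for $0\le l\le N-n$ the coefficient of $X^{-l-1}$ in $P\varphi$ is $y(X^lP)$. Therefore
\begin{equation}\label{eq:Pade}
\deg(P\varphi-\widetilde P)\le-(N-n+2)=m-n\qquad\textrm{for } P\in\{F_1,F_2,P_1,P_2\}.
\end{equation}
Since
\[
A=\widetilde P_1P_2-P_1\widetilde P_2=P_1(P_2\varphi-\widetilde P_2)-P_2(P_1\varphi-\widetilde P_1),
\]
we get $\deg A\le m$.

\medskip

\noindent\textsl{Non-vanishing.} Suppose that $A=0$, and write $\widetilde P_1/P_1=\widetilde P_2/P_2=C/D$ in lowest terms. Then $D$ divides $P_1$ and $P_2$, so $\deg D\le\delta$. As $\deg P_1\ge n-\delta$, we deduce from \eqref{eq:Pade} that $\deg(\varphi-C/D)\le m-2n+\delta$. For $i=1,2$, the polynomial
\[
F_iC-\widetilde F_iD=D(F_i\varphi-\widetilde F_i)-F_iD(\varphi-C/D)
\]
thus has degree at most $m+2\delta-n<0$, and it vanishes. So $D$ divides the coprime polynomials $F_1$ and $F_2$, and $D$ is constant. Since $\deg\widetilde P_1<\deg P_1$, this forces $\widetilde P_1=0$. The coefficient of $X^{\deg P_1-1}$ in $\widetilde P_1$ is $y(1)$ times the leading coefficient of $P_1$, so $y(1)=0$. But then \eqref{eq:y} gives
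\[
|y(X^k)|=|y(X^k-\xi^k)|<1\qquad(0\le k\le N),
\]
which contradicts $y\ne0$.

\medskip

\noindent\textsl{Estimates.} The coefficients of $B$ are $\ll e^{2x'}$. From the identity $(X-\xi)B(X,\xi)=P_1(X)P_2(\xi)-P_1(\xi)P_2(X)$, we also get $\|B(X,\xi)\|\ll e^{(1-w)x'}$. We apply \eqref{eq:y} to the coefficient of each power of $X$ in $B(X,T)$, and then to $B(\xi,T)$. This yields
\begin{align*}
\|A\|&\ll e^{-(3/2+\eta)x}\max\{e^{2x'},\ e^{(w+1)x+(1-w)x'}\}\le e^{x'-\eta x},\\
|A(\xi)|&\ll e^{-(3/2+\eta)x}e^{(w+1)x+(1-w)x'}\le e^{x-w(x'-x)-\eta x}.
\end{align*}
For large $x$, the factor $e^{-\eta x}$ absorbs the implied constants.
\end{proof}

\section{Existence of long gaps}\label{sec:existence}

\begin{Lem}\label{Lem:alternative}
Let $t\in\cT$ be large, and suppose that no long gap has its right endpoint in $(2t/3,t]$. Then there is a non-zero $A\in\bZ[X]_{\le m}$ with
\[
h(A)<t\AND v(A)\ge(w/6-1)t.
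\]
\end{Lem}

\begin{proof}
By Proposition~\ref{Prop:descent}, it is enough to find $x,x'\in\cT$ with $x+t/6\le x'\le\min\{t,3x/2\}$. Such an $x$ is at least $t/3$, hence large. Let $z$ be the smallest element of $\cT\cap[2t/3,t]$. If $z\le5t/6$, we take $x=z$ and $x'=t$. Otherwise $2t/3$ lies in a gap $(x,z)$. This gap is not long, and we take $x'=z$.
\end{proof}

\begin{Prop}\label{Prop:long}
There are long gaps with arbitrarily large endpoints.
\end{Prop}

\begin{proof}
Suppose not. Then Lemma~\ref{Lem:alternative} applies to each large $t\in\cT$. Put $\theta=5\delta-2$. As $w\ge31\delta$, we have $w/6-1>\theta+1$. So $v(A)-\theta h(A)$ is not bounded from above on the non-zero elements of $\bZ[X]_{\le m}$. By additivity, there are infinitely many irreducible $V\in\bZ[X]_{\le m}$ with $v(V)\ge\theta h(V)$.

Choose such a $V$ with $b=h(V)$ large, and let $t$ be the largest element of $\cT$ with $t\le b$. By assumption, $b\le3t/2$. The polynomial $A$ attached to $t$ by Lemma~\ref{Lem:alternative} satisfies $h(A)<b$, so it is coprime to $V$. Lemma~\ref{Lem:res} now gives
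\[
\theta t\le\min\{v(V),v(A)\}\le m(b+t)+\GrO(1)\le(5\delta-5)t+\GrO(1).
\]
This is impossible for large $b$.
\end{proof}

\section{Lower bound on the ordinary exponent}\label{sec:omega}

We now compare the polynomials of Sections~\ref{sec:gaps} and~\ref{sec:descent} to find gaps that are much longer.

\begin{Prop}\label{Prop:omega}
Under the hypothesis \eqref{eq:hyp}, we have $\displaystyle\omega_n(\xi)>\frac{n^3}{93\,\delta^2}$.
\end{Prop}

\begin{proof}
By Propositions~\ref{Prop:gap} and~\ref{Prop:long} and by \eqref{eq:V}, there are irreducible polynomials $V$ of degree $d\le\delta/2$, with $b=h(V)$ arbitrarily large, such that
\[
v(V)\ge(n-3\delta)b-\GrO(1)\ge13\delta b-\GrO(1).
\]
Let $t$ be the largest element of $\cT$ with $t\le b$. It tends to infinity with $b$. We claim that
\begin{equation}\label{eq:left}
t<9\delta b/n.
\end{equation}
Indeed, a non-zero $A\in\bZ[X]$ with $\deg A\le2\delta$ and $h(A)<t$ is coprime to $V$. For this pair, the right-hand side in Lemma~\ref{Lem:res} is at most $5\delta b/2+\GrO(1)<v(V)$. Therefore
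\begin{equation}\label{eq:test}
v(A)-d\,h(A)\le\deg(A)\,b+\GrO(1).
\end{equation}
If Lemma~\ref{Lem:alternative} applies to $t$, we use the polynomial $A$ that it provides. Since
\[
\frac w6-1-d\ge\frac{31n}{96}-\frac n{16}-\frac n{32}=\frac{11n}{48},
\]
we get $t\le96\delta b/(11n)+\GrO(1)$. Otherwise, some long gap has its right endpoint in $(2t/3,t]$. We take for $A$ the power given by Proposition~\ref{Prop:gap} for this gap, where $2t/9\le\ell\le t$. Then \eqref{eq:Va} and \eqref{eq:test} give $(n-4\delta)\ell\le\delta b+\GrO(1)$, so that $t\le6\delta b/n+\GrO(1)$. In both cases \eqref{eq:left} follows.

\medskip

In particular $t<9b/16$, so $b$ lies in a long gap $(t,t')$. We next claim that
\begin{equation}\label{eq:right}
t'>nb/(9\delta).
\end{equation}
Let $W^a$ and $\ell$ be given by Proposition~\ref{Prop:gap} for this gap, so that $b/3\le\ell\le t'$. If $W=V$, then $t'>ab$, and \eqref{eq:right} follows from \eqref{eq:V}. If $W\ne V$, Lemma~\ref{Lem:res} gives
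\[
\min\{v(V),v(W^a)\}\le\delta b+d\ell+\GrO(1).
\]
The right-hand side is at most $4\delta\ell+\GrO(1)$, whereas $v(W^a)\ge13\delta\ell-\GrO(1)$. So the minimum is $v(V)$, and $(n-4\delta)b\le\delta t'/2+\GrO(1)$. This again implies \eqref{eq:right}.

\medskip

Let $Q$ be the principal factor of the gap $(t,t')$. By \eqref{eq:vQ}, \eqref{eq:left} and \eqref{eq:right}, we have
\[
v(Q)\ge\frac{7n}8\,t'-\GrO(1)\AND h(Q)\le t\le\frac{81\delta^2}{n^2}\,t'.
\]
As $t'$ is arbitrarily large, we conclude that $\omega_n(\xi)\ge7n^3/(648\delta^2)>n^3/(93\delta^2)$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We first collect what we have proved in a single statement.

\begin{Thm}\label{Thm:structure}
Let $\xi$ be a transcendental real number, and suppose that $\homega_n(\xi)>2n-\delta$ with $\delta\le n/16$. Then $\omega_n(\xi)>n^3/(93\delta^2)$, and there is an integer $d$ such that
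\[
1\le d<\frac{9\delta^2}{n}\AND\omega_d(\xi)\ge n-3\delta.
\]
\end{Thm}

\begin{proof}
The first assertion is Proposition~\ref{Prop:omega}. Propositions~\ref{Prop:gap} and~\ref{Prop:long} provide infinitely many irreducible polynomials $V$ satisfying \eqref{eq:V}, with $\deg V\le\delta/a<9\delta^2/n$. We take for $d$ a degree which occurs infinitely often.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Put $\delta=\sqrt n/3$. If $n\ge29$, then $\delta\le n/16$ and $9\delta^2/n=1$, so Theorem~\ref{Thm:structure} shows that $\homega_n(\xi)\le2n-\delta$. For $4\le n\le28$ we have $\delta<2$, and this inequality follows from the bound $\homega_n(\xi)\le2n-2$ of \cite[Theorem 1.1]{Poels}. For $n\le3$ it follows from \eqref{eq:DS}.

Now suppose that $\omega=\omega_n(\xi)$ is finite, and put $\delta=(n/12)\sqrt{n/\omega}\le n/12$. If $\omega\le16n/9$, then $\homega_n(\xi)\le\omega\le2n-\delta$. Otherwise $\delta<n/16$. In that case, $\homega_n(\xi)>2n-\delta$ would give $\omega>n^3/(93\delta^2)=144\,\omega/93$ by Theorem~\ref{Thm:structure}, which is absurd.
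\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:T}]
If $\tau=\limsup\omega_n(\xi)/n$ is finite, Theorem~\ref{Thm:main} gives
\[
\limsup_{n\to\infty}\frac{\homega_n(\xi)}n\le2-\frac1{12\sqrt\tau}.
\]
If $\omega_e(\xi)=\infty$ for some $e$, then Lemma~\ref{Lem:small} with $\delta=n/16$ shows that $\homega_n(\xi)\le31n/16$ as soon as $n>16e/15$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:mult}]
Suppose that the inequality fails. Then $\homega_n^{(r)}(\xi)>2n-\delta$ for some $\delta$ with $\delta<n/16$ and $(6r+5)\delta<n$. So \eqref{eq:hyp} holds, and at each large $x$ there is a solution whose roots have multiplicity at most $r$. Apply Proposition~\ref{Prop:gap} to such a solution, in a long gap supplied by Proposition~\ref{Prop:long}. We obtain an integer $a\le r$ with $(6a+5)\delta\ge n$, a contradiction.
\end{proof}

\begin{Rem}\label{Rem:open}
Under \eqref{eq:hyp}, the proof of Proposition~\ref{Prop:omega} yields infinitely many pairs of irreducible polynomials $Q,V$ with
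\[
n-\delta\le\deg Q\le n,\qquad\deg V<\frac{9\delta^2}n,\qquad h(Q)\le\frac{9\delta}n\,h(V),
\]
and $\min\{v(Q),v(V)\}\ge(n-3\delta)h(V)-\GrO(1)$. When $\delta/n$ is small, these pairs nearly attain the Liouville-type bound of Lemma~\ref{Lem:res}, although $V$ has much smaller degree and much larger height than $Q$. Excluding them would give $\homega_n(\xi)\le(2-c)n$ for every $\xi$. Since $Q$ varies with $V$, the theorems of Roth and Schmidt do not apply, and we leave this question open.
\end{Rem}

\end{document}
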